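# Optimal ultradifferentiable classes for analytic sums of squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the optimal regularity class of a Hörmander sum of squares with polynomial coefficients can be prescribed. Every class given by a weight of positive index is the smallest semiregular class in which some such operator is hypoelliptic, and positivity of the index is necessary. In particular every real number $s\ge1$ is an optimal Gevrey exponent, and the exponent need not be attained. There is also a sum of squares which is hypoelliptic in a quasianalytic class and in every Gevrey class of order $s>1$, but is not analytic hypoelliptic.

## 1. Introduction

This paper asks which ultradifferentiable classes occur in the regularity theory of *analytic sums of squares*. By this we mean operators $P=\sum X_j^2$, where the $X_j$ are real analytic vector fields satisfying the bracket condition. Such an operator is smooth hypoelliptic [H] and locally $\mathcal G^s$-hypoelliptic for large $s$ [DZ], but it need not be analytic hypoelliptic [BG]. Hypoellipticity passes from smaller to larger classes, by Métivier [M] in the Gevrey scale and by Cordaro and Fürdös [CF] for admissible Denjoy–Carleman classes. So one would like to know the smallest class in which $P$ is hypoelliptic.

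Fürdös [F] asked how hypoellipticity in one class bears on hypoellipticity in another, and suggested that general classes might carry finer information than the Gevrey scale. His examples do not yet show this. An analytic operator of principal type is hypoelliptic in all semiregular classes or in none. For constant coefficients the threshold is a Gevrey class, and quasianalytic hypoellipticity forces ellipticity [F, Appendix A].

For sums of squares, Christ [C1] proved that
$$\partial_x^2+x^{2(p-1)}\partial_{t_1}^2+x^{2(q-1)}\partial_{t_2}^2,\qquad p\le q,$$
is $\mathcal G^s$-hypoelliptic exactly for $s\ge q/p$. For further work on Gevrey thresholds see [BT], [ABM], [Ch], [BM]. In every case known to us in which the threshold has been determined, it is rational and attained. We show that the general picture is very different. Loosely stated, our result is the following.

**Theorem.** *Let $\omega$ be a weight with an index. Then $\mathcal E^{\{\omega\}}$ is the smallest class in which some analytic sum of squares is hypoelliptic if and only if the index is positive. The coefficients can be taken to be polynomials.*

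The precise statements are Theorem 2.4 and Corollary 2.5. For index greater than $1/2$ our operators have step two and a symplectic characteristic manifold. We have not tried to keep the dimension small, and we do not treat weights whose growth exponent oscillates over a long interval.

The mechanism is a periodic flow. One of the vector fields runs around closed orbits which accumulate at the origin, and on each turn it drifts slightly in a further variable. We prove that the optimal weight is the least ratio, over all orbits, of the mean size of the symbol to this drift (Theorem 4.1). This agrees with the phase space heuristics of Christ [C2]. Although the data are polynomial, the mean depends transcendentally on the orbit. It can be made to read a prescribed function from a single real coefficient.

Several tools are borrowed.

- The passage to a nonlinear eigenvalue problem is classical; see [C1], [CHL]. Without the flow, our step two operator is a relative of the model in [ABM].
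- Complex dilations come from [AC], and the logarithmic substitution in Section 5 from [DV].
- The use of a reflection in Section 6 is modelled on spectral points of definite type [LMM].
- Generating functions by polynomial differential equations, and storing information in a real parameter, are familiar from analog computation; see [BP].

Section 2 states the results and Section 3 gives a criterion for hypoellipticity. Section 4 introduces two operators, which are analysed in Sections 5 and 6. Section 7 constructs the flow and proves the main theorem.

## 2. Statement of main results

**Definition 2.1.** A *weight sequence* is a positive log-convex sequence $\mathbf M=(M_k)$ with $M_0=1$ and $M_k^{1/k}\to\infty$. A *weight matrix* $\mathfrak M$ is a pointwise totally ordered family of weight sequences. Consider the estimates
$$|\partial^\beta u|\le \mathrm{const}\cdot B^{|\beta|}M_{|\beta|}$$
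on compact sets. The Roumieu class $\mathcal E^{\{\mathfrak M\}}$ requires them for some $B>0$ and $\mathbf M\in\mathfrak M$. The Beurling class $\mathcal E^{(\mathfrak M)}$ requires them for all $B$ and $\mathbf M$. We write $[\mathfrak M]$ for either case.

As in [F], $\mathfrak M$ is *[semiregular]* if $M_k^{1/k}/k\to\infty$ for all $\mathbf M\in\mathfrak M$ and an estimate $M_{k+1}\le B^{k+1}M'_k$ holds. In the Roumieu case it must hold for every $\mathbf M$ with some $\mathbf M'$, and in the Beurling case for every $\mathbf M'$ with some $\mathbf M$.

**Definition 2.2.** A *weight* is a positive continuous non-decreasing function $\omega$ on $[1,\infty)$ with $\log\lambda=o(\omega(\lambda))$. The class $\mathcal E^{\{\omega\}}$ is the Roumieu class of the sequences
$$M^{\omega,A}_k=\sup_{\lambda\ge1}\lambda^ke^{-\omega(\lambda)/A},\qquad A>0.$$
If $\omega$ is $C^1$, put $\iota_\omega=\lambda\omega'/\omega$. We say that $\omega$ has *index* $\sigma$ if $\iota_\omega\le1$ for large $\lambda$ and $\iota_\omega\to\sigma$.

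For the weight functions of [BMT] this is the usual class. It depends only on the order of magnitude of $\omega$ at infinity, and $\lambda^{1/s}$ gives $\mathcal G^s$. By [RS, Proposition 4.6], the inclusion $\mathcal E^{\{\omega\}}\subseteq\mathcal E^{[\mathfrak M]}$ holds if and only if for every $A$
$$M_k^{\omega,A}=O(B^kM_k)\tag{2.1}$$
for some $B,\mathbf M$ (Roumieu case), respectively for all $B,\mathbf M$ (Beurling case). In particular $\mathcal E^{\{\omega\}}\subseteq\mathcal G^s$ if and only if $\lambda^{1/s}=O(\omega)$.

**Definition 2.3.** An operator $P$ is *$[\mathfrak M]$-hypoelliptic* in $U$ if, on every open subset of $U$, each distribution $u$ with $Pu\in\mathcal E^{[\mathfrak M]}$ belongs to $\mathcal E^{[\mathfrak M]}$. A weight $\omega$ is *critical* for $P$ if the following hold in all small neighborhoods of the origin:

1. For every [semiregular] $\mathfrak M$, the operator $P$ is $[\mathfrak M]$-hypoelliptic if and only if $\mathcal E^{\{\omega\}}\subseteq\mathcal E^{[\mathfrak M]}$.
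2. $P$ is analytic hypoelliptic if and only if $\lambda=O(\omega)$.

**Theorem 2.4.** *Let $0<\sigma\le1$. There are $\varepsilon>0$ and a family $P_\alpha$, $0\le\alpha\le1$, of analytic sums of squares, with coefficients polynomial in the variables and in $\alpha$, which has the following property. If a $C^1$ weight satisfies*
$$\iota_\omega\le1,\qquad|\iota_\omega-\sigma|\le\varepsilon\qquad\text{for large }\lambda,$$
*then $\omega$ is critical for $P_\alpha$ for a dense set of $\alpha$.*

*If $\sigma>1/2$, the vector fields and their first brackets span the tangent space, and $\operatorname{Char}P_\alpha$ is a symplectic manifold independent of $\alpha$.*

**Corollary 2.5.** *A weight of index $\sigma$ is critical for some analytic sum of squares if and only if $\sigma>0$.*

*Proof.* By [DZ], a critical weight satisfies $\lambda^{1/s}=O(\omega)$ for some $s$. The converse is Theorem 2.4. ∎

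**Corollary 2.6.** *For every real $s_0\ge1$, each of the intervals $[s_0,\infty)$ and $(s_0,\infty)$ is the set of $s$ for which some polynomial sum of squares is $\mathcal G^s$-hypoelliptic near the origin.*

*Proof.* Take $\omega=\lambda^{1/s_0}$ and $\omega=\lambda^{1/s_0}/\log\lambda$ for large $\lambda$. ∎

**Corollary 2.7.** *For every semiregular weight sequence $\mathbf M$ there is a polynomial sum of squares of step two which is $[\mathbf M]$-hypoelliptic and $\mathcal G^s$-hypoelliptic for all $s>1$, but not analytic hypoelliptic.*

*Proof.* The function $\omega_{\mathbf M}(\lambda)=\sup_k\log(\lambda^k/M_k)$ is $o(\lambda)$. Let $\lambda/\omega(\lambda)$ increase to infinity so slowly that $\omega$ has index $1$ and $\omega_{\mathbf M}=o(\omega)$. Then (2.1) holds for all $A$ and $B$. ∎

This applies, for instance, to the quasianalytic sequence $M_k=\prod_{j=1}^kj\log(j+e)$.

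## 3. Hypoellipticity and complex frequencies

In this section $P$ is an analytic sum of squares in variables $(x,t)$, $t\in\mathbb R^2$. We assume that its coefficients do not depend on $t$ and that it is elliptic for $x\ne0$. For $\zeta=\tau+i\eta\in\mathbb C^2$ let
$$P(\zeta)=-e^{-i\zeta\cdot t}Pe^{i\zeta\cdot t}$$
act on functions of $x$. Let $\mathcal O$ be the unit ball or the whole $x$-space. Norms without subscript are $L^2$ norms or the corresponding operator norms.

Let $\omega$ be a weight such that $\omega/\lambda$ is non-increasing and $\omega/\lambda^{c}$ is non-decreasing for some $c>0$. In particular $\omega$ is Lipschitz. We consider two conditions.

**(R)** For every $\varepsilon>0$ there is $c>0$ with the following property. On $\{|\tau|>1/c,\ |\eta|<c\,\omega(|\tau|)\}$ there is a holomorphic family $R(\zeta)$ of operators on $L^2(\mathcal O)$ such that $R(\zeta)P(\zeta)=\mathrm{Id}$ on $C_0^\infty(\mathcal O)$ and $\|R(\zeta)\|\le c^{-1}e^{\varepsilon|\eta|}$.

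**(N)** For every large $\lambda$ there are $\zeta$ and $v\in L^2(\mathcal O)$ with
$$P(\zeta)v=0,\qquad |\zeta|\ge\lambda,\qquad|\eta|=O(\omega(\lambda)),\qquad\|v\|\le1.$$
Moreover $\|v\|_{L^2(|x|<\delta)}\to1$ as $\lambda\to\infty$, for every $\delta>0$.

**Proposition 3.1.** *Let $\mathfrak M$ be [semiregular], or let $\mathcal E^{[\mathfrak M]}$ be the analytic class.*

1. *Assume (R) and $\mathcal E^{\{\omega\}}\subseteq\mathcal E^{[\mathfrak M]}$. If $Pu$ is of class $[\mathfrak M]$ near $0$, then the $t$-derivatives of $u$ satisfy the estimates of the class in $L^2$ near $0$.*
2. *Assume (N). If $P$ is $[\mathfrak M]$-hypoelliptic near $0$, then $\mathcal E^{\{\omega\}}\subseteq\mathcal E^{[\mathfrak M]}$.*

We use the microlocal elliptic theorem
$$\operatorname{WF}_{[\mathfrak M]}u\subseteq\operatorname{WF}_{[\mathfrak M]}Pu\cup\operatorname{Char}P\tag{3.1}$$
and the fact that $\operatorname{WF}_{[\mathfrak M]}u$ projects onto the singular support [F, Proposition 3.5 and Theorem 3.6].

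*Proof.* (1) The function $u$ is smooth, and by (3.1) it is of class $[\mathfrak M]$ where $x\neq0$. Multiply it by cutoffs in $x$ and in $t$ to obtain $v\in C_0^\infty$. For small $\delta$, the $t$-derivatives of $F=-Pv$ satisfy the estimates of the class on $|t|\le3\delta$.

Apply (R) with $\varepsilon=\delta/2$ and $c$ small, and fix $\lambda_0>1/c$. Up to an entire $L^2$-valued function of $t$ we have
$$v=\mathcal K*F,\qquad\mathcal K(t)=(2\pi)^{-2}\int_{|\tau|\ge\lambda_0}e^{it\cdot\tau}R(\tau)\,d\tau .$$
For $|t|\ge\delta$, insert a Gaussian convergence factor and move the contour to $\tau+ic(\omega(|\tau|)-\omega(\lambda_0))t/|t|$. This gives
$$\|\partial^\beta\mathcal K(t)\|=O\Big(\int_{|\tau|\ge\lambda_0}(2|\tau|)^{|\beta|}e^{-c\delta\omega(|\tau|)/2}d\tau\Big)=O\big(2^{|\beta|}M^{\omega,A}_{|\beta|}\big),\qquad A=\frac4{c\delta}.$$

Put $k=|\beta|+3$. Take an Ehrenpreis cutoff $\chi_k(t)$, equal to $1$ on $|t|\le2\delta$ and supported in $|t|\le3\delta$, with $|\partial^\gamma\chi_k|\le(\mathrm{const}\cdot k)^{|\gamma|}$ for $|\gamma|\le k$. On $|t|\le\delta$, the term $\partial^\beta\mathcal K*((1-\chi_k)F)$ is controlled by the last bound and (2.1). The term $\mathcal K*\partial^\beta(\chi_kF)$ is controlled by the derivatives of $\chi_kF$ of order at most $k$, since $R(\tau)$ is bounded. These derivatives obey the estimates of the class by Leibniz' rule, because $M_j\le M_k^{j/k}$ and $k=o(M_k^{1/k})$ (with $O$ in the analytic case). The three extra derivatives are harmless by semiregularity.

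(2) Consider the Banach space of $L^2$ solutions of $Pu=0$ in $\{|x|,|t|<2\delta\}$. On it we have
$$\sup_{|x|,|t|\le\delta}|\partial^\beta u|\le\mathrm{const}\cdot B^{|\beta|}M_{|\beta|}\|u\|.$$
In the Beurling case this holds for all $B,\mathbf M$ by uniform boundedness. In the Roumieu case it holds for some $B,\mathbf M$ by Baire's theorem. Here $\mathfrak M$ has a countable cofinal subset, since $\sum2^{-k}\arctan M_k$ embeds it in $\mathbb R$.

Taking $u=e^{i\zeta\cdot t}v$ gives $\lambda^k=O((2B)^kM_ke^{3\delta|\eta|})$. Since $\delta$ is arbitrary, (2.1) follows. ∎

**Remark 3.2.** Suppose that the derivatives of $u$ in some group of variables satisfy the estimates of the class in $L^2$. With the same cutoffs one sees that the dual variables of this group vanish on $\operatorname{WF}_{[\mathfrak M]}u$. If they have no common zero on $\operatorname{Char}P$ and $Pu$ is of class $[\mathfrak M]$, then so is $u$, by (3.1).

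## 4. Sums of squares attached to a periodic flow

We call a polynomial vector field $Y$ *tame* if it is complete and the map $(s,y)\mapsto e^{sY}y$ and each of its derivatives grow at most polynomially. Let $d$ be even, and let $Y$ be tame and divergence free on $\mathbb R^{d-3}$. For $\xi=(\xi_1,\xi_2,y)\in\mathbb R^{d-1}$ put
$$W_0=\xi_1\partial_{\xi_2}-\xi_2\partial_{\xi_1}+\xi_1Y,\qquad H=\langle\xi\rangle=(1+|\xi|^2)^{1/2}.$$
The flow $\Phi_\theta$ of $W_0$ rotates $(\xi_1,\xi_2)$ and moves $y$ by $e^{sY}$, where $s$ is the increment of $\xi_2$. It is $2\pi$-periodic and preserves volume. The reflection $\mathcal R:\xi_1\mapsto-\xi_1$ reverses $W_0$ and maps each orbit to itself. The words *even* and *odd*, applied to functions, refer to $\mathcal R$.

Fix even integers $\ell\ge\deg W_0$, $N\le K$ and $D\ge2$, and put $L=K+D$. Let $g_0(\xi)$ be an even vector-valued polynomial of degree at most $K$. For $q=(r,q')\in\mathbb R^d$ write $\xi=q'/r$ and set
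$$W=r^\ell W_0,\qquad f=r^N,\qquad g^2=r^{2K}|g_0(\xi)|^2+|q|^{2L},\qquad X=W+f\partial_{t_2}.$$
In the coordinates $q$, the field $W$ is divergence free and has homogeneous polynomial coefficients of degree $\ell+1$. Also $g^2$ is a sum of squares of polynomials.

For $r\ne0$ we let $\Phi_\theta$ act at fixed $r$, and put
$$\overline F=\frac1{2\pi}\int_0^{2\pi}F\circ\Phi_\theta\,d\theta,\qquad\mathcal IF=\frac{r^{-\ell}}{2\pi}\int_0^{2\pi}(\theta-\pi)F\circ\Phi_\theta\,d\theta .$$
Then $W\mathcal IF=F-\overline F$. The operator $\mathcal I$ reverses parity, and odd functions have mean zero.

Let $J$ be the standard complex structure on $\mathbb R^d$, and let $p\in\mathbb R^d$, $x_0\in\mathbb R$, $n\ge1$. Our operators are
$$P_1=\sum_{j=1}^d\big(\partial_{q_j}+p_j\partial_{t_1}+(Jp)_j\partial_{t_2}\big)^2+\Delta_p+X^2+(g^2+|p|^4)\Delta_t,$$
$$P_2=\partial_{x_0}^2+x_0^{2n}\Delta_q+\sum_{j=1}^d\big(|q|^N\partial_{q_j}\big)^2+X^2+(g^2+x_0^{2n})\Delta_t .$$
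Both are polynomial sums of squares of the kind considered in Section 3, with $x=(q,p)$ and $x=(x_0,q)$ respectively. The operator $P_1$ has step two. Its characteristic set is given by the vanishing of $x$ and of the dual variables of $x$, so it is symplectic.

For $P_1$ we put $n=1$. Define
$$h=\lambda^{-n/(n+1)},\qquad E(q)=\lambda\big(g(q)^2+dh^2\big)^{1/2},\qquad\mu(\lambda)=\min_{r\ne0}\frac{\overline E}{f}.\tag{4.1}$$
The minimum exists because $\overline E/f$ is a proper function of $(r,\xi)$, $r\neq0$. The quotient $\mu/\lambda$ is non-increasing, and $\mu/\lambda^{1/(n+1)}$ is non-decreasing.

**Theorem 4.1.** *There are an even integer $C_0$ and a number $N_0$, depending only on $D$, $n$, $d$ and the degree and growth exponents of $Y$, such that the following holds for $N\ge N_0$.*

1. *If $\ell=C_0$, then $\mu$ is critical for $P_1$.*
2. *If $\ell=N-C_0$ and $\frac n{n+1}\big(1-\frac NK\big)>\frac{C_0}N$, then $\mu$ is critical for $P_2$.*

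From now on $C$ denotes exponents which depend only on the data listed in the theorem and may change from line to line. We take $N$, hence also $K$ and $L$, large compared with all of them. The signs $\lesssim$, $\approx$ and $O$ hide constants independent of $\lambda$. Put
$$\rho=h^{1/L},\qquad m(q)=\min(1,|q|+\rho).$$
Thus each $\rho^{-C}$ is as small a power of $1/h$ as we wish. We have
$$E\gtrsim\lambda m^L,\qquad|\partial^\beta E|\lesssim m^{-C}E\quad(|\beta|\le2),\qquad\mu\lesssim\lambda h^{1-N/K}\le\lambda\rho^{K-N}.\tag{4.2}$$
For the last bound take $\xi=0$ and $r=h^{1/K}$ in (4.1).

Fix a symmetric $\chi_0\in C_0^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. The next lemma redistributes the drift $f$ along each orbit in proportion to $E$. Its exponents do not depend on $\ell$.

**Lemma 4.2.** *Let $N-\ell$ be large and $0<\delta<1/2$. There is an odd real function $\psi\in C_0^2(\mathbb R^d)$, depending on $\lambda$, with the following properties.*

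*(a) Uniformly in $\delta$, we have $|\partial^\beta\psi|\lesssim\min(\delta,|r|)^{N-\ell-C}$ for $|\beta|\le2$, and $\mu|q|^N|\nabla\psi|\lesssim E$.*

*(b) The functions $a=\mu(f+W\psi)$ and $\kappa=a/E$ are even, and $0\le\kappa\lesssim1$ for fixed $\delta$.*

*If $\mu=o(\lambda)$, $\delta$ is small and $\lambda$ is large, then also:*

*(c) $\max\kappa=1$, and $|\partial^\beta\kappa|\lesssim\rho^{-C}$ for $|\beta|\le2$.*

*(d) For a suitable exponent $C_1$, the sets $Z_j=\{\kappa\ge1-j\rho^{C_1}\}$, $j=1,2$, are compact and invariant under the flow. Outside $Z_1$ we have $1-\kappa\gtrsim m^C$. On $Z_2$,*
$$\kappa=\mu f/\overline E,\qquad\rho^2\lesssim|r|\lesssim\rho,\qquad m^K\lesssim\rho^{-C}h,\qquad|\partial^\beta\Phi_\theta|\lesssim\rho^{-C}\quad(|\beta|\le2).$$

*Proof.* Choose $c_1\ge1$ with $H\circ\Phi_\theta\lesssim H^{c_1}$ for all $\theta$. Then $H^{L/c_1}\lesssim\overline{H^L}\lesssim H^{c_1L}$. Put
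$$\chi=\chi_0(r/\delta)\,\chi_0\big(|r|^{c_1(D+1)}\overline{H^L}\big),\qquad\psi=\chi\,\mathcal I\big(f(E/\overline E-1)\big).$$
The cutoff $\chi$ is invariant. On its support $H^L\lesssim|r|^{-C}$, so $|q|\lesssim|r|^{1/2}$ and $|r|^L\le g\lesssim|r|^{K-C}$. Hence $\Phi_\theta$, $\chi$, $(E/\overline E)^{\pm1}$ and their derivatives of order at most two are $O(|r|^{-C})$ there. Since $\mu f\le\overline E$, this gives (a), and $\psi$ extends by zero to $r=0$. Moreover
$$\kappa=\chi\,\mu f/\overline E+(1-\chi)\,\mu f/E .$$

Where $\chi\ne1$ there are two cases. If $|r|\ge\delta$, then $\mu f/E\le\delta^{N-L}\mu/\lambda$. If $|r|<\delta$, then $g\ge|r|^LH^L\gtrsim|r|^{K-1}$, and (4.2) gives
$$\mu f\lesssim\lambda|r|^{N/K}h^{1-N/K}\big(|r|^{K-1}\big)^{N/K}\lesssim\delta^{N/K}E .$$
This proves (b).

Under the additional hypotheses, $\mu f\le E/4$ on the invariant set $\{\chi\ne1\}$, so $\kappa\le1/4$ there. Therefore $\max\kappa=1$, and $\kappa=\mu f/\overline E$ wherever $\kappa>1/4$. The derivative bounds in (c) follow from the formula for $\kappa$ and (4.2).

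Suppose $\kappa>1/4$. Then $\mu r^N\gtrsim\lambda h$, so $|r|\gtrsim h^{1/K}\ge\rho^2$. Consider
$$(E/\lambda f)^2=r^{2(K-N)}|g_0|^2+r^{2(L-N)}H^{2L}+dh^2r^{-2N}.$$
If $|r|/\rho$ exceeds a large constant, halving $r$ at fixed $\xi$ lowers this expression by at least $\frac12r^{2(L-N)}$. That is a fraction $\gtrsim|r|^C$ of its value, at every point of the orbit. By the minimality of $\mu$ we get $1-\kappa\gtrsim|r|^C$. Taking $C_1$ larger than this exponent gives (d). ∎

In the situation of (c) and (d) we write
$$\chi_1=\chi_0\big((1-\kappa)\rho^{-C_1}\big).$$
This function is invariant, supported in $Z_2$ and equal to $1$ on $Z_1$. By (c), $Z_1$ contains a ball of radius $\rho^C$. On $Z_2$ we have $\lambda h\le E\lesssim\rho^{-C}\lambda h$.

## 5. Operators of higher step

We prove Theorem 4.1(2). Take $C_0=N-\ell$ large enough for Lemma 4.2, and let $\mathcal O$ be the unit ball. By (4.2),
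$$\mu\lesssim\lambda^{\sigma'}\quad\text{for some }\sigma'<1-C_0/N.\tag{5.1}$$
Let $Z$ run through the fields $\partial_{x_0}$, $x_0^n\partial_{q_j}$, $|q|^N\partial_{q_j}$. With $\zeta^2=\zeta_1^2+\zeta_2^2$ we have
$$P_2(\zeta)=-\sum Z^2-(W+i\zeta_2f)^2+\zeta^2(g^2+x_0^{2n}).$$

**Condition (R).** Let $\lambda=|\tau|$, $|\eta|\le c\mu$ and $\phi=-\eta_2\psi$. The real part of the Dirichlet form of $e^{-\phi}P_2(\zeta)e^\phi$ is at least
$$\tfrac12\sum\|Zu\|^2+\|(W+i\tau_2f)u\|^2+\tfrac12\lambda^2\big(\|gu\|^2+\|x_0^nu\|^2\big)-c^2\|au\|^2-2\sum\|(Z\phi)u\|^2-O(\|u\|^2).$$
By scaling, $\|\partial_{x_0}u\|^2+\lambda^2\|x_0^nu\|^2\gtrsim(\lambda h)^2\|u\|^2$. So the positive terms dominate $\|Eu\|^2+\lambda^2\|x_0^nu\|^2$. By Lemma 4.2(a),(b) they absorb the negative terms if $c$ is small and $\lambda$ is large. The Lax–Milgram lemma gives an inverse of $P_2(\zeta)$, holomorphic in $\zeta$, of norm at most $e^{2|\eta|\sup|\psi|}$. Since $\sup|\psi|\to0$ as $\delta\to0$, (R) follows.

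**Condition (N).** Take $\zeta^2=\lambda^2$ and $i\zeta_2=\nu\ge0$. For $0<\epsilon<1$, the real elliptic operator $P_2(\zeta)-\epsilon\Delta_x$ has a principal Dirichlet eigenvalue, continuous in $\nu$, with a positive eigenfunction $e^\varphi$. We include the fields $\sqrt\epsilon\,\partial_{x_j}$ among the $Z$. A normalized eigenfunction $v$ with eigenvalue $\le0$ satisfies
$$\tfrac12\sum\|Zv\|^2+\lambda^2\big(\|gv\|^2+\|x_0^nv\|^2\big)\le\nu^2+O(1).\tag{5.2}$$
In particular the principal eigenvalue is positive for $\nu=0$.

Suppose that it is non-negative for some $\nu$, and put $b=W\varphi+\nu f$. Then
$$b^2+Wb+\sum\big((Z\varphi)^2+Z^2\varphi\big)\le\lambda^2(g^2+x_0^{2n}).$$
Let $v_1=\chi_0(\lambda hx_0)\chi_1(q)$ and $u=E^{-1/2}v_1$. Multiply by $u^2$ and integrate by parts. Since $\|\nabla_qu\|\lesssim\rho^{-C}\|u\|$ and $\rho^{-C}\le\lambda h$, we obtain
$$\|bu\|^2\lesssim\lambda^2\big(\|gu\|^2+\|x_0^nu\|^2\big)+\|\nabla u\|^2+\|u\|^2\lesssim\int Ev_1^2 .$$
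As $v_1$ is invariant,
$$\nu\int fv_1^2=\int bv_1^2\le\|bu\|\,\|E^{1/2}v_1\|\lesssim\int\overline Ev_1^2\le2\mu\int fv_1^2 .$$
So $\nu\lesssim\mu$, uniformly in $\epsilon$. Hence the principal eigenvalue vanishes for some $\nu\lesssim\mu$.

Now let $\epsilon\to0$. By (5.2) and the subelliptic estimate [H], the normalized null vectors have a subsequence converging in $L^2_{\rm loc}$. Since $\mu=o(\lambda)$, (5.2) also gives the concentration required in (N).

**Regularity in $q$.** Suppose that $\mathcal E^{\{\mu\}}\subseteq\mathcal E^{[\mathfrak M]}$ and that $P_2u$ is of class $[\mathfrak M]$ near $0$. By Proposition 3.1 and Remark 3.2, it remains to estimate the $(q,t)$-derivatives of $u$, knowing the estimates for the pure $t$-derivatives.

By (5.1) the class contains Gevrey cutoffs. Multiplying $u$ by such a cutoff in $x$, we get $v$ supported in $|x|<1$ with $P_2v$ of class $[\mathfrak M]$ for small $t$. Fix a large $k$ and put $\Lambda=BM_k^{1/k}$, with $B,\mathbf M$ from the known estimates. For $j\le k$, the $j$-th derivatives of $P_2v$ and the pure $j$-th $t$-derivatives of $v$ are $O(\Lambda^j)$. Here and below the constants are independent of $k$. By (5.1) and (2.1), after enlarging $\mathbf M$ in the Roumieu case,
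$$\epsilon_k:=k\Lambda^{-1+C_0/N}\to0.$$

Write $P_2=\sum X_i^2$ and $\varrho=|x_0|^n+|q|^N$. Apart from the field $\partial_{x_0}$, every coefficient $b$ is either $x_0^n$ or a polynomial in $q$ vanishing to order at least $N-C_0+1$. Hence
$$|\nabla_q^lb|\lesssim\Lambda^{-1+(C_0-1+l)/N}(1+\Lambda\varrho),\qquad l\ge0.$$
Let $\partial^\beta$ be a $(q,t)$-derivative of order $j\le k$. By Leibniz' rule, with $l$ in a bounded range:

- $[\partial^\beta,X_i]$ consists of derivatives of order $j+1-l$, $l\ge1$, with coefficients of total size $O(\epsilon_k\Lambda^{l-1}(1+\Lambda\varrho))$;
- $[[\partial^\beta,X_i],X_i]$ consists of derivatives of order $j+2-l$, $l\ge2$, with coefficients of total size $O(\epsilon_k\Lambda^{l-2}(1+\Lambda\varrho)^2)$.

Let $0\le\chi(t)\le1$ be a fixed cutoff with small support. The coefficients of $\partial_t$ are $O(\varrho)$, so $k|X_i\chi|\lesssim\epsilon_k\Lambda\varrho$. Also $|\operatorname{div}X_i|\lesssim\epsilon_k(1+\Lambda\varrho)$. Taking norms over $\operatorname{supp}\chi$ and maxima over $i$ and $|\beta|=j\le k$, put
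$$\mathsf A=\max\Lambda^{-j}\|\chi^{j+1}X_i\partial^\beta v\|,\qquad\mathsf B=\max\Lambda^{-j}\|\chi^j(\chi+\Lambda\varrho)\partial^\beta v\|.$$
Then $\mathsf B\lesssim\mathsf A+\Lambda$. Indeed, the first summand is controlled by Poincaré's inequality in $x_0$. The second is controlled by the fields $Z$ if $\partial^\beta$ contains a $q$-derivative, and by the known estimates otherwise.

Now pair the identity
$$\partial^\beta P_2v=\sum_i\big(X_i^2\partial^\beta+2X_i[\partial^\beta,X_i]+[[\partial^\beta,X_i],X_i]\big)v$$
with $\chi^{2j+2}\partial^\beta v$, and integrate the outer $X_i$ by parts. This gives $\mathsf A^2\lesssim\mathsf B+\epsilon_k\mathsf B(\mathsf A+\mathsf B)$. Hence $\mathsf B\lesssim\Lambda$ for large $k$. So the $k$-th derivatives of $v$ in $(q,t)$ are $O(\Lambda^{k+1})=O(B^{k+1}M_{k+1})$ in $L^2$ near $0$. This proves Theorem 4.1(2). ∎

## 6. Operators of step two

We prove Theorem 4.1(1). Now $h=\lambda^{-1/2}$, the integer $\ell=C_0$ is absorbed in the exponents $C$, and $\mathcal O=\mathbb R^{2d}$.

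### 6.1. A partial Fourier transform

For real $\tau\ne0$ substitute $p'=(\tau_1+\tau_2J)p$, and take the Fourier transform in $p'$ so that $ip'$ becomes $\nabla_w$. Then use $Q=q-w$ and $w$ as coordinates. The resulting unitary map $\mathcal U(\tau)$ transforms $P_1(\tau)$ into $\mathcal L(\tau)$, where
$$\mathcal L(\zeta)=-\Delta_w+\zeta^2\big(|w|^2+g(q)^2\big)-\big(V+i\zeta_2f(q)\big)^2+\zeta^{-2}(\Delta')^2 .$$
Here $q=Q+w$, $V=W(q)\cdot\nabla_Q$, $\nabla'=\nabla_w-\nabla_Q$ and $\Delta'=\nabla'\cdot\nabla'$. The field $V$ is skew-symmetric.

We define $P_1(\zeta)$ and $\mathcal L(\zeta)$ by closing their forms on the Schwartz space. At infinity $f^2=o(g^2)$ and $|p|^2=o(|p|^4)$. So for $|\eta|<|\tau|/4$ the forms are coercive up to a multiple of $\|u\|^2$. Their domains are independent of $\zeta$ and embed compactly in $L^2$. Thus both families are holomorphic and Fredholm of index zero, and they are invertible for real $\zeta$. Since $|p|^2+f^2\le2+g^2+|p|^4$, we have
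$$\operatorname{Re}\langle P_1(\zeta)u,u\rangle\ge\|\nabla_pu\|^2+\tfrac12|\tau|^2\langle(g^2+|p|^4)u,u\rangle-2|\eta|^2\|u\|^2.\tag{6.1}$$

**Lemma 6.1.** *Let $\varepsilon>0$ be small, $|\tau|\ge1$ and $|\eta|\le\varepsilon|\tau|/2$. Then $P_1(\zeta)$ is invertible if and only if $\mathcal L(\zeta)$ is. In that case*
$$\|P_1(\zeta)^{-1}\|\le\mathrm{const}(\varepsilon)\big(1+e^{O(\varepsilon|\eta|)}\|\mathcal L(\zeta)^{-1}\|\big).$$

*Proof.* Fix $\tau$, put $\lambda=|\tau|$, and identify the two $L^2$ spaces by $\mathcal U(\tau)$. For real $\zeta$ near $\tau$ we have $\mathcal U(\zeta)=\mathcal U(\tau)e^{s\cdot G}$. Here $G_1,G_2$ generate the unitary dilations and the rotations $e^{\theta J}$ in $p$, and
$$s_1\pm is_2=\log\frac{\zeta_1\pm i\zeta_2}{\tau_1\pm i\tau_2}.$$
Thus $s$ is holomorphic in $\zeta$ and $|s|\lesssim|\zeta-\tau|/\lambda$.

Let $\Pi_j$ be the projection onto the Hermite functions of $\lambda^{1/2}p$ of degree at most $j$, with arbitrary dependence on $q$. The $G_i$ are quadratic in the creation and annihilation operators. So for a constant $c_2$ depending only on $d$,
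$$\|(s\cdot G)^k\Pi_j\|\le(c_2|s|)^k(j+2)(j+4)\cdots(j+2k).$$
Hence $e^{\pm s\cdot G}\Pi_j$ and $\Pi_je^{\pm s\cdot G}$ are holomorphic for $|s|<1/(2c_2)$, with norm at most $(1-2c_2|s|)^{-1-j/2}$. The identities
$$\Pi_j\mathcal L^{-1}\Pi_j=\Pi_je^{s\cdot G}P_1^{-1}e^{-s\cdot G}\Pi_j,\qquad\Pi_jP_1^{-1}\Pi_j=\Pi_je^{-s\cdot G}\mathcal L^{-1}e^{s\cdot G}\Pi_j$$
therefore continue meromorphically from real points along the complex line $\tau+\mathbb C\eta$. The first one, used for all $j$, shows that $\mathcal L^{-1}$ has no pole where $P_1^{-1}$ has none.

For the converse take $\Pi=\Pi_j$ with $j=\lfloor\varepsilon\lambda\rfloor$. We have
$$-\Delta_p+\tfrac12\lambda^2|p|^4\ge\varepsilon(-\Delta_p+\lambda^2|p|^2)-\tfrac12\varepsilon^2\lambda^2\ge2\varepsilon^2\lambda^2(1-\Pi)-\tfrac12\varepsilon^2\lambda^2.$$
By (6.1), $R_1=(P_1(\zeta)+\lambda^2\Pi)^{-1}$ exists and has norm at most $(\varepsilon\lambda)^{-2}$. The assertion now follows from the second identity above and
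$$P_1^{-1}=R_1+\lambda^2R_1\Pi R_1+\lambda^4R_1\,\Pi P_1^{-1}\Pi\,R_1.\qquad∎$$

### 6.2. Condition (R)

From now on $m,\psi,a,\kappa,\chi_1$ are evaluated at $Q$ unless another argument is shown. For real $\nu$ with $|\nu|\le\mu$ put
$$\Delta'_\pm=e^{\mp\nu\psi}\Delta'e^{\pm\nu\psi},\qquad\varsigma=|\nu|m^{N-C}+\rho^{-1}.$$
The first two derivatives of $\nu\psi$ are $O(\varsigma)$, and $|\nabla\varsigma|\lesssim\varsigma^2$. Integration by parts gives $\|\varsigma\nabla'u\|^2\lesssim\|\Delta'u\|\|\varsigma^2u\|+\|\varsigma^2u\|^2$. With (4.2) we obtain
$$\|(\Delta'_\pm-\Delta')u\|\le\tfrac1{10}\|\Delta'u\|+O(\|\varsigma^2u\|),\qquad h^4\varsigma^4\lesssim1+\min\Big\{\frac{\nu^4}{\mu^4}\lambda^2m^{4K-C},\ \frac{\nu^4}{\lambda^2}\Big\}.\tag{6.2}$$

Let $\lambda=|\tau|$, $|\eta|\le c\mu$ and $\nu=-\eta_2$. The real part of the form of $e^{-\nu\psi}\mathcal L(\zeta)e^{\nu\psi}$ is at least
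$$\|\nabla_wu\|^2+\tfrac12\lambda^2\big(\|wu\|^2+\|g(q)u\|^2\big)-c^2\|\tilde au\|^2-O(h^4\|\varsigma^2u\|^2),$$
where
$$\tilde a=\mu\big(f(q)+V\psi\big)=a(q)+\mu W(q)\cdot\big(\nabla\psi(Q)-\nabla\psi(q)\big).$$
Since $|W|\lesssim1+g$, we have $|\tilde a|\lesssim E(q)+\lambda|w|$. Also $\lambda m^L\lesssim E(q)+\lambda|w|$. The positive terms dominate $\|(E(q)+\lambda|w|)u\|^2$, so they absorb the others for small $c$ and large $\lambda$. Thus $\|\mathcal L(\zeta)^{-1}\|\le e^{2|\eta|\sup|\psi|}$, and Lemma 6.1 gives (R).

By Proposition 3.1 and Remark 3.2, $P_1$ is hypoelliptic in every semiregular or analytic class containing $\mathcal E^{\{\mu\}}$. If $\mu\approx\lambda$, the proof is complete.

### 6.3. Energy estimates at the threshold

Assume $\mu=o(\lambda)$, and fix $\delta$ as in Lemma 4.2(c),(d). Take
$$\zeta^2=\lambda^2,\qquad i\zeta_2=(1+z)\mu,\qquad z\in\mathbb C,\ |z|\le h^{3/2},$$
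so that $|\eta|\lesssim\mu$. Put $\mathcal A_z=e^{-\mu\psi}\mathcal L(\zeta)e^{\mu\psi}$. We shall show that some $\mathcal A_z$ is not invertible. Then Lemma 6.1 gives a null vector of $P_1(\zeta)$, and (6.1) gives the concentration required in (N).

Introduce
$$\mathfrak a=\nabla_w+\lambda w,\qquad F=\mu f(q),\qquad\mathcal P=E(q)^2-\tilde a^2,\qquad U=\mathcal P|_{w=0}=(1-\kappa^2)E(Q)^2.$$
Since $-\Delta_w+\lambda^2|w|^2=\mathfrak a^*\mathfrak a+d\lambda$, the form of $\mathcal A_z$ is
$$\mathfrak l_z[u,v]=\mathfrak l_0[u,v]+z\,\mathfrak l'[u,v]-z^2\langle Fu,Fv\rangle,$$
where, with $\nu=\mu$ in $\Delta'_\pm$,
$$\mathfrak l_0[u,v]=\langle\mathfrak au,\mathfrak av\rangle+\langle Vu,Vv\rangle+\langle\mathcal Pu,v\rangle+\langle\tilde au,Vv\rangle-\langle Vu,\tilde av\rangle+h^4\langle\Delta'_+u,\Delta'_-v\rangle,$$
$$\mathfrak l'[u,v]=\langle Fu,Vv\rangle-\langle Vu,Fv\rangle-2\langle F\tilde au,v\rangle .$$

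Let $\gamma(w)$ be the normalized Gaussian with $\mathfrak a\gamma=0$. Write $u=u_0(Q)\gamma+u_\perp$ with $u_\perp$ orthogonal to $\gamma$. For each fixed $Q$, the spectral gap of the oscillator gives $\lambda\|u_\perp\|^2+\lambda^2\|wu_\perp\|^2\lesssim\|\mathfrak au\|^2$. Hence
$$\lambda^2\|wu\|^2\lesssim\|\mathfrak au\|^2+\lambda\|u\|^2,\qquad\lambda^2\int_{|w|\ge h^{1/2}}|wu|^2\lesssim\|\mathfrak au\|^2+\|u\|^2.\tag{6.3}$$
Lemma 4.2(d) and (4.2) give
$$U\gtrsim\lambda^2m^{2K+C}\ \text{ outside }Z_1,\qquad\lambda^2m^{4K-C}\lesssim\rho^{-C}+mU\ \text{ everywhere}.\tag{6.4}$$
For $|Q|,|w|\le1$ and $|\beta|\le2$ we have
$$|\partial_w^\beta F|+|\partial_w^\beta\tilde a|+|\partial_w^\beta V\tilde a|\lesssim\lambda(m+|w|)^{K-C},\qquad|\partial_w^\beta\mathcal P|\lesssim\lambda^2(m+|w|)^{2K-C}.\tag{6.5}$$
Globally, $|F|+|\tilde a|\lesssim\mu(1+g(q))$.

Let $\Omega=\{|Q|\le\delta_1,\ |w|\le\delta_1\}$, and define the energy
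$$\mathcal J[u]=\|u\|^2+\|\mathfrak au\|^2+\|Vu\|^2+h^4\|\Delta'u\|^2+\int_\Omega U|u|^2+\lambda^2\int_{\Omega^c}(1+g(q)^2)|u|^2 .$$
Put $\mathcal N=|F|+|\tilde a|+h^{-1}$ and $\mathcal C=Z_1\times\{|w|\le h^{1/2}\}$.

**Lemma 6.2.** *For small fixed $\delta_1$ and large $\lambda$,*
$$\mathcal J[u]\lesssim\operatorname{Re}\mathfrak l_0[u,u]+\rho^{-C}\|u\|^2,\qquad\int_{\mathcal C^c}\mathcal N^2|u|^2\lesssim\rho^{-C}\mathcal J[u].$$
*On $\mathcal C$ we have $\mathcal N\lesssim\rho^{-C}h^{-1}$ and $F\tilde a\gtrsim h^{-2}$.*

*Proof.* On $\Omega$, Taylor's formula and (6.5) give
$$\mathcal P=U+b(Q)\cdot w+O\big(\lambda^2m^{2K-C}|w|^2+\delta_1\lambda^2|w|^2\mathbf 1_{|w|\ge h^{1/2}}\big),\qquad|b|\lesssim\lambda^2m^{2K-C}.$$
For fixed $Q$ we have $\lambda\int w|u|^2dw=\operatorname{Re}\int\mathfrak au\,\bar u\,dw$. So the linear term, integrated over all $w$, contributes at most
$$\tfrac18\|\mathfrak au\|^2+O(\lambda^2m^{4K-C})\|u\|^2 .$$
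The first remainder obeys the same bound by (6.3), since $\lambda\le\lambda^2m^{2L}$. The error in (6.2) is also $O(1+\lambda^2m^{4K-C})$. By (6.3), the second remainder and the parts of these integrals with $|w|>\delta_1$ are $O(\delta_1)(\|\mathfrak au\|^2+\|u\|^2)$. By (6.4), for small $\delta_1$ all these errors are absorbed by $\frac12(\|\mathfrak au\|^2+\int_\Omega U|u|^2)$, up to $\rho^{-C}\|u\|^2$.

On $\Omega^c$ we have $\mathcal P-O(h^4\varsigma^4)\ge\frac12\lambda^2g(q)^2-o(\lambda^2)$. There either $|q|\ge\delta_1/2$ or $|w|\ge\delta_1/2$. Using (6.3) once more, we obtain the first inequality.

The second inequality is clear on $\Omega^c$. On $\Omega$ we have $\mathcal N\lesssim\lambda m^{K-C}+\lambda|w|\mathbf 1_{|w|\ge h^{1/2}}$. The term $\lambda m^{K-C}$ is $O(\rho^{-C}U^{1/2})$ outside $Z_1$ and $O(\rho^{-C}h^{-1})$ on $Z_1$. Since $h^{-1}\le\lambda|w|$ for $|w|\ge h^{1/2}$, the claim follows from (6.3).

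Finally, on $Z_1$ both $\mu f=\kappa\overline E$ and $a=\kappa E$ are at least $\frac12h^{-1}$. On $\mathcal C$ they differ from $F$ and $\tilde a$ by $O(\rho^{-C}h^{-1/2})$. ∎

On the lowest oscillator level, the form $\mathfrak l_0$ reduces to the transport operator
$$S=2aW+(Wa)=2a^{1/2}Wa^{1/2}$$
in the variable $Q$. The next lemma makes this precise.

**Lemma 6.3.** *Let $v=v_0\gamma$, where $v_0\in H^2$ is supported in $Z_2$, and put*
$$\|v_0\|_*=\|v_0\|+h^2\|\nabla^2v_0\|+\|Wv_0\|+\|U^{1/2}v_0\|.$$
*Then $\|Vv\|\lesssim\|v_0\|_*$, and for all $u$ in the form domain*
$$|\mathfrak l_0[u,v]-\langle u_0,Sv_0\rangle|\lesssim\rho^{-C}\mathcal J[u]^{1/2}\|v_0\|_* .$$

*Proof.* The coefficients are polynomials in $w$, so the region $|w|\ge h^{1/2}$ is negligible because of $\gamma$. Each factor $w$ in front of $\gamma$ counts as $h$. We have $\mathfrak av=0$ and $\|Vv\|\lesssim\|Wv_0\|+h\|\nabla v_0\|\lesssim\|v_0\|_*$.

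On $Z_2$ we have $\varsigma\lesssim\rho^{-C}h^{-1}$, so $h^2\|\Delta'_-v\|\lesssim\rho^{-C}\|v_0\|_*$. By (6.2) and (6.4), $h^2\|\Delta'_+u\|\lesssim\rho^{-C}\mathcal J[u]^{1/2}$.

The remaining terms equal $\langle u,(\mathcal P+2\tilde aV+(V\tilde a))v\rangle$. Expanding in $w$ by (6.5), we get
$$(\mathcal P+2\tilde aV+(V\tilde a))v=(Uv_0+Sv_0)\gamma+(v_1(Q)\cdot w)\gamma+v_2,$$
with $h^2\|v_1\|+\|v_2\|\lesssim\rho^{-C}\|v_0\|_*$. The term with $U$ is estimated by the Cauchy–Schwarz inequality. For the middle term use $w\gamma=\frac12h^2\mathfrak a^*\gamma$. ∎

### 6.4. Condition (N)

**Lemma 6.4.** *For $|z|\le h^{3/2}$ and $u$ in the domain of $\mathcal A_z$,*
$$\|\mathcal A_zu\|\gtrsim h^{-2}|\operatorname{Im}z|\,\|u\|.$$

*Proof.* We may assume $\|u\|=1$ and $\|\mathcal A_zu\|\le h^{-1/2}$. For all $v$,
$$|(\mathfrak l_z-\mathfrak l_0)[u,v]|\lesssim h^{3/2}(\|Vu\|+\|\mathcal Nu\|)(\|Vv\|+\|\mathcal Nv\|).\tag{6.6}$$
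By Lemma 6.2, $\|\mathcal Nu\|^2\lesssim\rho^{-C}(\mathcal J[u]+h^{-2})$. Taking $v=u$ in (6.6) and using that lemma again, we find
$$\mathcal J[u]\lesssim\rho^{-C}h^{-1/2},\qquad\|\mathcal Nu\|\lesssim\rho^{-C}h^{-1},\qquad\int_{\mathcal C}|u|^2=1-o(1).\tag{6.7}$$
The Fourier transform in $(Q,w)$ shows that $h^2\|\nabla^2u_0\|\lesssim h^2\|\Delta'u\|+\|u\|$.

We next show that $u$ is almost even. Put
$$v_0=\tfrac12a^{-1/2}\,\mathcal I\big(a^{-1/2}\chi_1^2(u_0-\mathcal Ru_0)\big),\qquad v=v_0\gamma.$$
The argument of $\mathcal I$ is odd, so $Sv_0=\chi_1^2(u_0-\mathcal Ru_0)$. On $Z_2$ we have $a\gtrsim h^{-1}$. The first two derivatives of $\log a$, $\chi_1$ and $\Phi_\theta$ are $O(\rho^{-C})$ there, and $U\circ\Phi_\theta\lesssim\rho^{-C}U$. Therefore
$$\|v\|\lesssim\rho^{-C}h,\qquad\|v_0\|_*\lesssim\rho^{-C}h\,\mathcal J[u]^{1/2},\qquad\|Vv\|+\|\mathcal Nv\|\lesssim\rho^{-C}.$$
By (6.6) and (6.7), $|\mathfrak l_0[u,v]|\lesssim\rho^{-C}h^{1/2}$. Lemma 6.3 now gives
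$$\tfrac12\|\chi_1(u_0-\mathcal Ru_0)\|^2=\langle u_0,Sv_0\rangle\lesssim\rho^{-C}h^{1/2}.$$
Let $\mathcal R$ act on $Q$ and $w$ simultaneously. Since $\|u_\perp\|\lesssim h\mathcal J[u]^{1/2}$, we get $\|u-\mathcal Ru\|_{L^2(\mathcal C)}\lesssim\rho^{-C}h^{1/4}$. With Lemma 6.2 and (6.7) this yields
$$\mathfrak l'[u,\mathcal Ru]=-2\int_{\mathcal C}F\tilde a|u|^2+O(\rho^{-C}h^{-7/4}),$$
which has modulus $\gtrsim h^{-2}$.

The reflection anticommutes with $V$, interchanges $\Delta'_+$ and $\Delta'_-$, and preserves $\tilde a$, $F$, $\mathcal P$ and $\mathfrak a^*\mathfrak a$. Hence the polynomial $z\mapsto\mathfrak l_z[u,\mathcal Ru]$ has real coefficients. Therefore
$$\|\mathcal A_zu\|\ge|\operatorname{Im}\mathfrak l_z[u,\mathcal Ru]|\ge|\operatorname{Im}z|\big(|\mathfrak l'[u,\mathcal Ru]|-2|z|\,\|Fu\|^2\big)\gtrsim h^{-2}|\operatorname{Im}z|.\qquad∎$$

*End of the proof of Theorem 4.1(1).* Suppose that $\mathcal A_z$ is invertible for all $|z|\le h^{3/2}$. On the boundary circle $|z^2-h^3|=2h^{3/2}|\operatorname{Im}z|$. By Lemma 6.4 and the maximum principle for $(z^2-h^3)\mathcal A_z^{-1}$,
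$$\|\mathcal A_0^{-1}\|\lesssim h^{1/2}.\tag{6.8}$$

Put $\Xi=\lambda(1-\kappa)$ and $v_0=a^{-1/2}\chi_1e^{-\Xi}$. Then $Sv_0=0$. The function $1-\kappa$ is non-negative and has second derivatives $O(\rho^{-C})$, so $|\nabla\kappa|^2\lesssim\rho^{-C}(1-\kappa)$. On $Z_2$ it follows that
$$h^2|\nabla\Xi|^2+h^2|\nabla^2\Xi|+U\lesssim\rho^{-C}(1+\Xi).$$
The region $\Xi\ge1/\rho$ contains $Z_2\setminus Z_1$ and contributes $O(h^\infty)$ to $\|v_0\|_*$. On the other hand, $\Xi\le1$ on a ball of radius $h^2$ around a maximum point of $\kappa$. Thus $\|v_0\|_*\lesssim\rho^{-C}\|v_0\|$.

Normalize $v=v_0\gamma$ and put $u=\mathcal A_0^{-1}v$. By (6.8) and Lemma 6.2, $\mathcal J[u]\lesssim h^{1/2}$. Lemma 6.3 gives
$$1=\mathfrak l_0[u,v]\lesssim\rho^{-C}h^{1/4},$$
which is false for large $\lambda$. So (N) holds, and Proposition 3.1(2) completes the proof. ∎

## 7. Prescribing the weight

### 7.1. Storing a function in a real number

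For $0\le\alpha\le1$ and $u\in\mathbb R^2$ put
$$S_\alpha(x)=\int_0^x\frac{\cos\alpha y}{1+y^2\sin^2\log\langle y\rangle}\,dy,\qquad F_\alpha(u)=\frac1{1+u_2^2}+\big(\log(1+u_2^2)-S_\alpha(u_1^2)\big)^2 .$$
For $R\ge1$ let $F_\alpha^*(R)=\min_{\langle u\rangle\le R}F_\alpha(u)$. Note that $F_\alpha\ge\langle u\rangle^{-2}$ and $F_\alpha^*\le1$.

**Lemma 7.1.** *Let $S_*$ be locally Lipschitz on $[1,\infty)$, with $0\le dS_*/d\log R\le1/4$. Then $F_\alpha^*\approx e^{-S_*}$ for a dense set of $\alpha$.*

*Proof.* Let $x_i=(e^{2\pi i}-1)^{1/2}$ for integers $i\ge1$. On the interval $|\log\langle y\rangle-\pi i|\le\pi/2$, $y>0$, the function $y|\sin\log\langle y\rangle|$ is comparable to $|y-x_i|$. More precisely, it equals $|y-x_i|(1+O(\langle y-x_i\rangle/x_i))$. Replacing the denominator by $1+(y-x_i)^2$ and integrating over $\mathbb R$ therefore causes an error $O(i/x_i)$. These errors are summable, so
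$$S_\alpha(x)=\pi e^{-\alpha}\sum_{x_i\le x}\cos\alpha x_i+O(1).$$
Put
$$D_i(\alpha)=\pi e^{-\alpha}\sum_{l\le i}\cos\alpha x_l-S_*(\sqrt{x_i}).$$
On any interval of length $2\pi/(3x_i)$, the oscillation of $D_i$ is at most an absolute constant $c_3$.

Start, for any large $i$, with an arbitrary interval $I_i\subset[0,1]$ of this length. Since $x_{i+1}\ge4x_i$, it contains an interval of length $2\pi/(3x_{i+1})$ on which $\cos\alpha x_{i+1}\ge\frac12$, and one on which $\cos\alpha x_{i+1}\le-\frac12$. Let $I_{i+1}$ be the first if $D_i$ is negative at the midpoint of $I_i$, and the second otherwise. Continue in this way, and let $\alpha$ be the common point of the intervals.

The increments of $S_*(\sqrt{x_i})$ lie in $[0,\frac12]$, and $\frac12<\pi/(2e)$. So $D_i(\alpha)$ has bounded steps, decreases when it exceeds $c_3$, and increases when it is below $-c_3$. It is therefore bounded. Hence $S_\alpha(R^2)=S_*(R)+O(1)$.

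If $\langle u\rangle\le R$ and $F_\alpha(u)\le1$, then $\log(1+u_2^2)\le S_*(R)+O(1)$. This gives the lower bound for $F^*_\alpha$. For the upper bound we may assume that $S_*(R)$ is large. Take $u_1=R/2$ and $\log(1+u_2^2)=S_\alpha(u_1^2)$. Then $u_2=O(R^{1/8})$ and $F_\alpha(u)\approx e^{-S_*(R)}$. ∎

### 7.2. Construction of the flow

All objects in this subsection depend polynomially on $\alpha$, and all exponents are uniform in $\alpha$.

Let $Y$ be tame and $G$ a polynomial, and put $\Theta=\int_0^sG\circ e^{s'Y}ds'$. We can extend $Y$ by a variable $z\in\mathbb R$ or $v\in\mathbb R^2$ in three ways:
$$\dot z=G,\qquad\dot v=G\,(-v_2,v_1),\qquad\dot v=G\,v_1^2\,(-v_2,v_1).\tag{7.1}$$
The flows are translation by $\Theta$, rotation by $\Theta$, and
$$v\mapsto\frac{(v_1,\ v_2+|v|^2v_1\Theta)}{\big((1+v_1v_2\Theta)^2+v_1^4\Theta^2\big)^{1/2}} .$$
The last map is a shear followed by rescaling to the original length, so its denominator is at least $(1+|v|^2|\Theta|)^{-1}$. Thus all three extensions are tame. From the initial values $0$ and $(1,0)$ they produce
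$$\Theta,\qquad(\cos\Theta,\sin\Theta),\qquad(1,\Theta)/\langle\Theta\rangle.$$
Any polynomial in the previous variables which vanishes at the initial point can serve as $\Theta$, by taking its derivative along $Y$ as $G$.

Start with the constants $u$ and the variable $s$, and put $x=su_1^2$. We obtain successively
$$\langle x\rangle^{-2},\quad\log\langle x\rangle,\quad\sin\log\langle x\rangle,\quad\langle x\sin\log\langle x\rangle\rangle^{-2},\quad\cos\alpha x,\quad S_\alpha(x),$$
and likewise $\log(1+s^2u_2^2)$. So there are a tame field $Y_0$ in variables $(u,z)$ with $Y_0u=0$, a point $z^0$ and a polynomial $G$ such that
$$F_\alpha(u)=G\big(e^{Y_0}(u,z^0)\big).$$

**Lemma 7.2.** *There are a tame divergence free field $Y$, an even vector-valued polynomial $g_1(\xi)$ and an integer $b$ such that the flow of $W_0$ has the following properties.*

1. *For every $u$ there is an orbit on which $|g_1|\lesssim F_\alpha(u)$ and $H\lesssim\langle u\rangle^b$.*
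2. *For every orbit there is $R\ge1$ such that $\overline{|g_1|}\gtrsim F^*_\alpha(R)$ and $H\gtrsim R^b$ on the orbit.*

*Proof.* Let $A$ be a high even power of $\langle u\rangle$, and put $T=A^2$. Add to $Y_0$ three constants $e_1,e_2,e_3$, and two variables $v,v'$ of the third type in (7.1) with $T$ in place of $G$. Call the result $Y_1$. Add a variable $z'$ with $\dot z'=-z'\operatorname{div}Y_1$. The new field is divergence free. It is tame, because $z'$ is multiplied by the Jacobian of the inverse flow. One more constant, if necessary, makes $d$ even. This defines $Y$.

Write $s=\xi_2$, and let $b$ be large and even. The components of $g_1$ are
$$e_1,\qquad e_2,\qquad Ae_2-1,\qquad e_3-\langle u\rangle^b,\qquad\xi_1^2+\xi_2^2-4,$$
$$T(|v|^2-1),\qquad T(v_2-Tsv_1),\qquad ATv_1^2\,|z-z^0|^2,$$
$$T(|v'|^2-1),\qquad T(v_2'-T(s-1)v_1'),\qquad AT(v_1')^2(G-e_1)^2 .$$
The second row tests the initial value near $s=0$. The third tests the output near $s=1$.

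(1) Take the orbit with $\xi_1^2+\xi_2^2=4$ on which
$$(u,z)=e^{sY_0}(u,z^0),\qquad v=\frac{(1,Ts)}{\langle Ts\rangle},\qquad v'=\frac{(1,T(s-1))}{\langle T(s-1)\rangle},$$
$$e_1=F_\alpha(u),\qquad e_2=1/A,\qquad e_3=\langle u\rangle^b,$$
and the remaining variables vanish. The last entries of the second and third rows are $O(A\langle u\rangle^C/T)=O(\langle u\rangle^C/A)$, where $C$ depends only on $Y_0$ and $G$. Since $F_\alpha\ge\langle u\rangle^{-2}$, the claim follows when $A$ is a high enough power and $b$ is large.

(2) If $\overline{|g_1|}$ exceeds a small fixed constant, take $R=1$. Otherwise take $R=\langle u\rangle$. The first row is constant on the orbit. It gives
$$|e_1|\le\overline{|g_1|},\qquad\frac1{2A}\le\overline{|g_1|},\qquad H\ge\tfrac12R^b,$$
and it shows that $(\xi_1,\xi_2)$ runs on a circle of radius close to $2$.

The orbit therefore spends a time $\gtrsim1/T$ in $\{|s|\le1/T\}$. So this set contains a point of the orbit with $|g_1|\le T/10$. At that point $\big||v|^2-1\big|\le\frac1{10}$ and $|v_2|\le|v_1|+\frac1{10}$. Hence $|v_1|\ge\frac12$, and so $|z-z^0|^2\le1/A$. In the same way there is a point with $|s-1|\le1/T$ and $|G-e_1|^2\le1/A$. Since $Y_0$ is tame,
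$$|F_\alpha(u)-e_1|\lesssim\langle u\rangle^CA^{-1/2}.$$
For large $|u|$ this gives $F_\alpha(u)\le2|e_1|\le2\overline{|g_1|}$. For bounded $u$ use $\overline{|g_1|}\ge1/(2A)$. ∎

### 7.3. Proof of Theorem 2.4

If $\sigma>1/2$, we use $P_1$ and $n=1$. Otherwise we use $P_2$ with any $n$ such that $(n+1)\sigma>1$. Put
$$\vartheta_0=\frac{(n+1)\sigma-1}n\in(0,1].$$
Take $Y,g_1,b$ from Lemma 7.2. Fix an even $D$ with $D\vartheta_0-2\ge32\,b\deg g_1$, and then a large even $K$. If $\sigma=1$, let $N=K$. Otherwise let $N$ be the least even integer greater than $K\vartheta_0$. Put
$$j=\lfloor K/\deg g_1\rfloor,\qquad g_0=g_1^{\otimes j},$$
so that $|g_0|=|g_1|^j$. For large $K$ the hypotheses of Theorem 4.1 hold for all $\alpha$, and $L/j\le2\deg g_1$. This defines $P_\alpha$, and $\mu$ is critical for it.

We compute $\mu$. By (4.1),
$$\overline E/f\approx\lambda h\,|r|^{-N}\Big(1+|r|^K\,\overline{|g_0|}/h+|r|^L\,\overline{H^L}/h\Big).$$
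Since $N\le K<L$, the minimum over $r$ is attained, up to a constant factor, when the larger of the last two terms equals $1$. Lemma 7.2 and Jensen's inequality give
$$\mu(\lambda)\approx\lambda h\,\inf_{R\ge1}\max\Big\{\big(F_\alpha^*(R)^j/h\big)^{1/K},\ h^{-1/L}R^b\Big\}^N.\tag{7.2}$$

Let $\omega$ be as in the theorem. For large $\lambda$ define $R(\lambda)$ and $S_*$ by
$$h^{-1/L}R(\lambda)^b=\big(e^{-jS_*}/h\big)^{1/K}=\Big(\frac{\omega(\lambda)}{\lambda h}\Big)^{1/N}.\tag{7.3}$$
With $\vartheta=((n+1)\iota_\omega-1)/n$, differentiation gives
$$\frac{d\log R}{d\log(1/h)}=\frac{L\vartheta-N}{bNL},\qquad\frac{dS_*}{d\log R}=\frac{bL}j\cdot\frac{N-K\vartheta}{L\vartheta-N}.$$
For $\vartheta=\vartheta_0$ we have $L\vartheta-N\ge D\vartheta_0-2>0$ and $0\le N-K\vartheta\le2$. So the second derivative displayed is at most $1/8$ there. If $\sigma<1$, then $N-K\vartheta_0>0$. If $\sigma=1$, then $N-K\vartheta\ge0$ because $\iota_\omega\le1$.

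Hence, if $\varepsilon$ is small, $R(\lambda)$ increases to infinity, and $S_*$ is a function of $R$ with $0\le dS_*/d\log R\le1/4$. Extend it as a constant to small $R$.

By Lemma 7.1, $F^*_\alpha\approx e^{-S_*}$ for a dense set of $\alpha$. In (7.2) the first entry of the maximum is non-increasing in $R$, and the second is increasing. By (7.3) both are comparable to $(\omega/(\lambda h))^{1/N}$ at $R=R(\lambda)$. Therefore $\mu\approx\omega$, and $\omega$ is critical for $P_\alpha$. ∎
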